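\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\R{\mathbb R}
\def\B{\mathbb B}
\def\Leb{{\mathcal L}^d}
\def\E{{\mathcal E}}
\def\dd{{\rm d}}
\def\a{\alpha}
\def\g{\gamma}
\def\de{\delta}
\def\e{\varepsilon}
\def\l{\lambda}
\def\s{\sigma}
\def\k{\kappa}
\def\pa{\partial}
\def\dfc{{\rm def}}
\def\inte{{\rm int}\,}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title[Dimension-free stability]{Dimension-free stability for the Brunn-Minkowski and Pr\'ekopa-Leindler inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that the Minkowski average of two measurable sets of unit volume in $\R^d$ has volume at most $1+\de$. We prove that changing each set by a volume $C\de$ turns the pair into a pair of convex sets, and changes the average by a volume at most $C\de$. The rate is optimal, and $C$ does not depend on the dimension. In the same way, every near extremal triple for the midpoint Pr\'ekopa-Leindler inequality is within $C\de$ in $L^1$ of a log-concave one. It follows that, for equal volumes, the best constant in the quadratic stability estimate for arbitrary sets agrees with the one for convex bodies up to an absolute factor.
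\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper shows that near equality in the Brunn-Minkowski inequality forces near convexity, at the optimal rate and with a constant that is the same in all dimensions. The two sets have equal volume and are otherwise arbitrary. The argument also gives the corresponding statement for the Pr\'ekopa-Leindler inequality. We state the two results in turn, and then describe the proof.

\subsection{The Brunn-Minkowski inequality in high dimension}
Let $E,F\subset\R^d$ be measurable sets with $|E|=|F|=1$, where $|\cdot|$ is outer Lebesgue measure. By the Brunn-Minkowski inequality their average $\frac12(E+F)$ has volume at least $1$. Equality requires the two sets to be translates of one convex set, up to null sets. The stability problem asks what can be said when
\begin{equation}\label{hyp}
\Big|\frac{E+F}2\Big|\le 1+\de\,,\qquad \de>0\,.
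\end{equation}
It has two parts. One wants to show that $E$ and $F$ are nearly convex, and one wants to bound the asymmetry
\[
\a(E;F)=\frac12\,\inf_{x\in\R^d}|E\Delta(x+F)|\,.
\]

For convex sets only the second part arises, and Figalli, Maggi and Pratelli \cite{FMP09,FMP10} proved that
\begin{equation}\label{convex case}
\a(E;F)^2\le\Gamma(d)\,\de\,.
\end{equation}
We let $\Gamma(d)$ denote the best constant in \eqref{convex case} for convex sets. It grows polynomially \cite{FMP10}, and the estimate of Kolesnikov and Milman \cite[Section 12]{KM} reads $\Gamma(d)\le C\,d^{9/2}$ in our normalization. The role of the dimension for convex sets is also the subject of \cite{EK}. Carlen and Maggi \cite{CM} allowed one of the two sets to be arbitrary, and obtained $\a(E;F)^4\le C(d)\,\de$ with $C(d)$ exponential in $d$. The exponent $2$ in that setting is due to Figalli, Maggi and Mooney \cite{FMM} for balls, and to Barchiesi and Julin \cite{BJ} for general convex sets.

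For two arbitrary sets, Christ \cite{Christ} proved a qualitative result and Figalli and Jerison \cite{FJ} a quantitative one. Van Hintum, Spink and Tiba \cite{HST} showed that when $E=F$ the distance to the convex hull is linear in $\de$. The sharp exponents for general pairs were found by Figalli, van Hintum and Tiba \cite{FHT23}, see also \cite{FHT24}. They prove that $\a(E;F)^2\le C(d)\,\de$, and their proof rests on the linear estimate
\begin{equation}\label{hull}
|{\rm co}(E)\setminus E|+|{\rm co}(F)\setminus F|\le 2^{\,C d^8}\,\de\,,
\end{equation}
which holds if $\de$ is small in terms of $d$. Our main result is that, once the distance to convex sets is measured by the symmetric difference, the dimension plays no role in the linear estimate.

\begin{theorem}\label{thm: BM}
There is an absolute constant $C$ with the following property. Let $d\ge1$, and let $E,F\subset\R^d$ be measurable sets of unit volume satisfying \eqref{hyp}. Then there are compact convex sets $K_E$ and $K_F$ of equal volume such that
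\begin{equation}\label{main}
|E\Delta K_E|+|F\Delta K_F|+\Big|\frac{E+F}2\,\Delta\,\frac{K_E+K_F}2\Big|\le C\,\de\,.
\end{equation}
\end{theorem}

The last term in \eqref{main} shows that the convex pair has deficit at most $C\de$. Stability estimates for convex bodies therefore pass to arbitrary sets with no further loss in the dimension.

\begin{corollary}\label{cor}
If $d\ge2$ and $E,F$ are as in Theorem \ref{thm: BM}, then
\[
\a(E;F)^2\le C\,\Gamma(d)\,\de
\]
with an absolute constant $C$. In particular $\a(E;F)^2\le C\,d^{9/2}\,\de$.
\end{corollary}

\begin{remark}\label{rem: sharp}
{\rm Three examples explain the form of \eqref{main}.

(i) The rate is optimal. Let $E=F$ be a cube with a very small central ball of volume $\de$ removed. Then \eqref{hyp} holds, and $|E\Delta K|\ge\de$ for every convex set $K$.

(ii) Convex hulls cannot be used. If $E=F=[0,1]^d\cup\{(\frac12,\dots,\frac12,2)\}$, then $\de=2^{-d}$ while $|{\rm co}(E)\setminus E|=1/d$. So the constant in \eqref{hull} is at least exponential, as one sees by lowering the added point towards the cube.

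(iii) One cannot require $K_E$ and $K_F$ to be translates. Let $E$ be the unit cube, and obtain $F$ by multiplying $\lfloor d/2\rfloor$ of its sides by $e^{r}$ and as many by $e^{-r}$. As $r\to0$, the deficit has order $d\,r^2$ and $\a(E;F)$ has order $d\,r$. In particular $\Gamma(d)\ge d/C$ for $d\ge2$.}
\end{remark}

\begin{remark}
{\rm The results of \cite{CM,FHT23} also cover sets of different volumes, or equivalently the combinations $tE+(1-t)F$ with $t\ne1/2$. Ours do not. We use the symmetry of the midpoint in Lemma \ref{lemma: transfer} and in \eqref{half}.}
\end{remark}

\subsection{Improvement of the Pr\'ekopa-Leindler inequality}
Call a triple $(f,g,h)$ of non-negative measurable functions on $\R^d$ {\em admissible} if
\[
h\Big(\frac{x+y}2\Big)^2\ge f(x)\,g(y)\,,\qquad\forall x,y\in\R^d\,.
\]
The Pr\'ekopa-Leindler inequality states that then $(\int h)^2\ge\int f\int g$. The first stability estimate for arbitrary functions is due to B\"or\"oczky, Figalli and Ramos \cite{BFR}. In \cite{FHT25} it is proved that $f$ and $g$ lie within $C(d)\sqrt\de$ of translates of one log-concave function, and within $C(d)\,\de$ if $f=g$; see also \cite{MR} for another approach. We obtain the linear rate for all admissible triples, again uniformly in the dimension.

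\begin{theorem}\label{thm: PL}
There is an absolute constant $C$ with the following property. Let $d\ge1$, $\de>0$, and let $(f,g,h)$ be admissible, with $\int f=\int g=1$ and $\int h\le1+\de$. Then there is an admissible triple $(f_0,g_0,h_0)$ of log-concave functions such that
\[
\int_{\R^d}|f-f_0|+|g-g_0|+|h-h_0|\le C\,\de\,.
\]
\end{theorem}

\subsection{Holes and symmetric couplings}
We now outline the proof of Theorem \ref{thm: BM}, which uses no earlier stability theorem. Set $G=\frac12(E+F)$, and let $K$ minimize $|G\setminus K|+R\,|K\setminus G|$ among convex sets, for a large absolute constant $R$. The part of $G$ outside $K$ is handled by moving the facets of a polytope close to $K$. The main task is to bound the set of holes $H=K\setminus G$.

By minimality, a martingale can spread the mass of $H$ over $K$ until its density is at most $1/R$. Roughly speaking, the points of $H$ are then convex combinations of points of $G$. But such a combination may involve $d+1$ points, whereas \eqref{hyp} concerns only two, one from $E$ and one from $F$. To bridge the gap we use measures on pairs of points of the form
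\begin{equation}\label{form}
\pi=e^{W(z)-\psi(x)-\psi(y)}\,\dd x\,\dd y\,,\qquad z=\frac{x+y}2\,,\qquad\mbox{$W$ and $\psi$ convex}\,.
\end{equation}
They have two useful properties. First, although $E\ne F$, the set $G$ looks convex to any such $\pi$ with bounded marginals: the pairs with $x,y\in G$ and $z\notin G$ have mass of order $\de$ (Lemma \ref{lemma: transfer}). Second, $\pi$ can be chosen so that the midpoints $z$ cover $H$, while $x$ and $y$ are rarely both in $H$ (Lemma \ref{lemma: coupling}).

Suppose that $|H|$ is much larger than $\de$, and let $p(z)$ be the conditional probability that $x\in G$ given $z$. By symmetry, the two properties say that essentially $p\le1/2$ on $H$ and $p\ge1/2$ everywhere. Moreover $p$ is nearly log-concave, up to a normalizing factor whose effect can be made small (Lemma \ref{lemma: spread}). We then repeat the construction, now keeping $x$ and $y$ from both lying in $\{p<0.9\}$. For many $z\in H$ this gives $p(x)\,p(y)>p(z)^2$ by a definite margin, which is a contradiction.

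Several ingredients come from elsewhere. Lemma \ref{lemma: transport} is a form of McCann's displacement convexity \cite{McCann} along the generalized geodesics of \cite{AGS}. Lemma \ref{lemma: cut} extends the hyperplane cuts of Hadwiger and Ohmann \cite{HO}, and matched partitions of this kind are central in \cite{FHT23}. The measures \eqref{form} solve an entropic transport problem. That the H\"older and Pr\'ekopa inequalities propagate convexity through such problems is an idea of Fathi, Gozlan and Prod'homme \cite{FGP}. The use of entropy maximization under a convex order constraint was suggested by the work of Hua, Song and Tudose \cite{HuST} on Talagrand's convexity problem.

\section{Transport and cuts}
To treat both theorems at once we fix $\omega\in\R^d$. {\em From now on $\dd x$, $|\cdot|$, and all densities refer to the measure $e^{\omega\cdot x}\Leb$}, where $\Leb$ is Lebesgue measure. We identify an absolutely continuous measure with its density. In integrals over pairs $(x,y)$ we write $z=(x+y)/2$, unless stated otherwise. By the Pr\'ekopa-Leindler inequality,
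\begin{equation}\label{BM}
\Big|\frac{A+B}2\Big|^2\ge|A|\,|B|\,,\qquad\mbox{for compact $A,B$}\,.
\end{equation}
The image of $f(x)g(y)\,\dd x\,\dd y$ under the midpoint map has density
\[
f\diamond g\,(z)=2^d\,e^{\omega\cdot z}\int f(z+v)\,g(z-v)\,\dd\Leb(v)\,.
\]
If $\beta$ is log-concave, the same inequality shows that $\beta\diamond\beta$ is log-concave, and that $(f\diamond\beta,g\diamond\beta,h\diamond\beta)$ is admissible whenever $(f,g,h)$ is. All sets and supports below lie in a large open ball $\B$.

\begin{lemma}\label{lemma: transport}
Let $\xi_0,\xi_1$ be densities of equal finite mass, let $\psi:\R^d\to\R$ be convex, and let $s\in(0,1)$. Write $z=(1-s)x+sy$. There are a coupling $\g$ of $\xi_0$ and $\xi_1$ that maximizes $\int\psi(z)\,\dd\g$, and convex functions $\psi^0,\psi^1$, such that:
\begin{enumerate}
\item[(i)] $\psi(z)\le(1-s)\psi^0(x)+s\,\psi^1(y)$ on $\B\times\B$, with equality $\g$-a.e.;
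\item[(ii)] $\pa\psi(z)=\{\nabla\psi^0(x)\}=\{\nabla\psi^1(y)\}$ for $\g$-a.e. $(x,y)$;
\item[(iii)] if $q_0,q_1,h\ge0$ are Borel functions, $h$ is bounded, and
\[
h(z)\ge(q_0\xi_0)(x)^{1-s}\,(q_1\xi_1)(y)^s\,,\qquad\forall x,y\,,
\]
then the image of $q_0(x)^{1-s}q_1(y)^s\,\g$ under $z$ is at most $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Kantorovich duality for a continuous cost on the compact set $\overline\B\times\overline\B$, see \cite[Theorem 5.10]{Villani}, gives potentials satisfying (i) for every optimal $\g$. We may take
\[
(1-s)\,\psi^0(x)=\sup_{y\in\B}\,\psi((1-s)x+sy)-s\,\psi^1(y)\,,\qquad x\in\R^d\,,
\]
and likewise for $\psi^1$, so that both potentials are convex. Where equality holds in (i), each subgradient of $\psi$ at $z$ is a subgradient of $\psi^0$ at $x$ and of $\psi^1$ at $y$. Since convex functions are differentiable a.e., (ii) follows.

To prove (iii), assume first that $\psi$ is uniformly convex. Then so are the potentials. The gradients $T_0,T_1$ of their Legendre transforms are thus Lipschitz, with symmetric non-negative derivatives. Let $m$ be the law under $\g$ of the common gradient $\theta$ in (ii). We have
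\[
x=T_0(\theta)\,,\qquad y=T_1(\theta)\,,\qquad z=T(\theta)\,,\qquad\mbox{where $T=(1-s)T_0+sT_1$}\,.
\]
As $T_0$ sends null sets to null sets, $m$ is absolutely continuous. By (ii), $T_0$ and $T_1$ are injective on a set of full $m$-measure. So is $T$: if $T(\theta)=T(\theta')$, then monotonicity gives $(T_0(\theta)-T_0(\theta'))\cdot(\theta-\theta')=0$, whence $T_0(\theta)=T_0(\theta')$. Since $\det\nabla T\ge(\det\nabla T_0)^{1-s}(\det\nabla T_1)^s$, the area formula shows that $z$ has a density $\zeta$ with
\[
\zeta(z)\le\xi_0(x)^{1-s}\,\xi_1(y)^s\qquad\mbox{$\g$-a.e.}
\]
(The weight $e^{\omega\cdot x}$ cancels here.) Thus $q_0(x)^{1-s}q_1(y)^s\le h(z)/\zeta(z)$, which gives (iii).

In general, let $\g$ be a weak limit point of the optimal couplings for $\psi+|x|^2/n$. It is optimal for $\psi$. The marginals are fixed, so by Lusin's theorem (iii) passes to the limit for bounded $q_0,q_1$. Monotone convergence removes this restriction.
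\end{proof}

\begin{lemma}\label{lemma: cut}
Let $A,B,G$ be compact, with $|A|=|B|$ and $\frac12(A+B)\subset G$. Let $V=\max_iV_i$, where the $V_i$ are finitely many affine functions with distinct gradients, and set $Q_i=\{V=V_i\}$. There are compact sets $A_i\subset A$ and $B_i\subset B$ such that $|A_i|=|B_i|$, $\frac12(A_i+B_i)\subset G\cap Q_i$, and
\[
\de_i:=|G\cap Q_i|-|A_i|\ge0\,,\qquad\sum_i\de_i=|G|-|A|\,.
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lemma: transport} to $1_A$, $1_B$, $V$ and $s=1/2$, and let $\theta_i=\nabla V_i$. If $\g(z\in Q_i)=0$, take $A_i=B_i=\emptyset$. Otherwise set
\[
A_i=\{x\in A:\theta_i\in\pa\psi^0(x)\}\,,\qquad B_i=\{y\in B:\theta_i\in\pa\psi^1(y)\}\,.
\]
By (ii), $|A_i|=|B_i|=\g(z\in Q_i)$, and these numbers add up to $|A|$. Fix $(x,y)\in A_i\times B_i$ with $z\in Q_i$ and equality in (i). If $z'$ is the midpoint of any $(x',y')\in A_i\times B_i$, then
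\[
V(z')\le\frac{\psi^0(x')+\psi^1(y')}2=V(z)+\theta_i\cdot(z'-z)=V_i(z')\,,
\]
so $z'\in Q_i$. Finally, $\de_i\ge0$ by \eqref{BM}.
\end{proof}

Every half-space and every convex polytope with non-empty interior is one of the cells $Q_i$ for some $V$. We define the {\em defect} of a compact set $G$ as
\[
\dfc(G)=\inf\Big\{|G|-|A|:\mbox{$A,B$ compact},\ |A|=|B|,\ \frac{A+B}2\subset G\Big\}\,.
\]
Lemma \ref{lemma: cut} gives
\begin{equation}\label{superadd}
\sum_i\dfc(G\cap Q_i)\le\dfc(G)\,.
\end{equation}

The next lemma converts information on an admissible triple into approximate log-concavity of its third member.

\begin{lemma}\label{lemma: transfer}
Let $(f,g,h)$ be an admissible triple of bounded Borel functions with compact support. Let $\xi_0,\xi_1,\psi,\g$ be as in Lemma \ref{lemma: transport}, with $s=1/2$. Set $q_0=f/\xi_0$ and $q_1=g/\xi_1$, with value $0$ where the denominator vanishes. Let $\rho$ be the image of $\sqrt{q_0(x)q_1(y)}\,\g$ under the midpoint map. Then $\rho\le h$. Moreover, if $W:\R^d\to\R$ is convex and $k(x,y)=e^{W(z)-\psi(x)-\psi(y)}$, then
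\begin{equation}\label{transfer}
\iint\Big(h(x)h(y)-h(z)^2\Big)_+\,k\,\dd x\,\dd y\le2\iint(h-\rho)(x)\,h(y)\,k\,\dd x\,\dd y\,.
\end{equation}
\end{lemma}

\begin{proof}
The bound $\rho\le h$ is Lemma \ref{lemma: transport}(iii). We estimate from both sides the integral
\[
I=\iint f(x)\,g(y)\,e^{W(z)-\psi^0(x)-\psi^1(y)}\,\dd x\,\dd y\,.
\]
Since $f\ge q_0\xi_0$ and $g\ge q_1\xi_1$,
\[
I\ge\iint q_0(x)\,q_1(y')\,e^{W((x+y')/2)-\psi^0(x)-\psi^1(y')}\,\dd\g(x,y)\,\dd\g(x',y')\,.
\]
The same holds with primed and unprimed variables exchanged. We average the two integrands and bound their arithmetic mean below by their geometric mean. The convexity of $W$ and the equality in Lemma \ref{lemma: transport}(i) then give
\begin{equation}\label{I below}
I\ge\iint\rho(x)\,\rho(y)\,k(x,y)\,\dd x\,\dd y\,.
\end{equation}

Next fix $z\in\R^d$ and $r>0$, and set
\begin{align*}
a(v)&=1_{\{f(z+v)g(z-v)>r\}}\,e^{-\psi^0(z+v)-\psi^1(z-v)}\,,\\
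b(v)&=1_{\{h(z+v)h(z-v)>r\}}\,e^{-\psi(z+v)-\psi(z-v)}\,.
\end{align*}
Pairing $z+v$ with $z+v'$, and $z-v'$ with $z-v$, we find $b((v+v')/2)^2\ge a(v)\,a(-v')$. Hence $\int a\,\dd\Leb\le\int b\,\dd\Leb$ by the Pr\'ekopa-Leindler inequality. Also, $a$ vanishes identically if $r\ge h(z)^2$. Integrating in $r$, and then in $z$, we obtain
\[
I\le\iint\min\{h(x)h(y),h(z)^2\}\,k(x,y)\,\dd x\,\dd y\,.
\]
By \eqref{I below}, the left-hand side of \eqref{transfer} is at most $\iint(h(x)h(y)-\rho(x)\rho(y))\,k$. As $k$ is symmetric and $\rho\le h$, this proves \eqref{transfer}.
\end{proof}

\section{Convex order and symmetric couplings}
For finite measures with compact support, we write $\nu\prec\s$ if $\int\phi\,\dd\nu\le\int\phi\,\dd\s$ for all convex Lipschitz functions $\phi$. This forces equal masses. We need two classical facts.

By Strassen's theorem \cite{Strassen}, $\nu\prec\s$ if and only if some Markov kernel carries $\nu$ to $\s$ and sends each point $x$ to a measure with barycenter $x$. By the minimax theorem \cite{Sion}, if $\Sigma$ is a convex and weakly compact set of measures on a compact set, then
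\begin{equation}\label{minimax}
\begin{split}
&\max_{\s\in\Sigma}\int\phi\,\dd\s\ge\int\phi\,\dd\nu\quad\mbox{for all convex Lipschitz $\phi$}\\
&\hspace{3cm}\Longrightarrow\quad\nu\prec\s\quad\mbox{for some $\s\in\Sigma$}\,.
\end{split}
\end{equation}

Throughout this section $K$ is a convex body, $W_0$ is a convex Lipschitz function on $\R^d$, and $U$ is a convex function that is finite on $\inte K$ and $+\infty$ elsewhere. We set
\[
\l=e^{W_0-U}\,.
\]
Note that $U$ is bounded below, so $\l$ and $\l\,U$ are bounded. We say that a density $\nu\le\l$ {\em spreads to level $\e$ at cost $\k$} if there is a density $\s$ with
\begin{equation}\label{spread}
\nu\prec\s\,,\qquad\s\le\e\,\l\,,\qquad\int W_0\,(\s-\nu)=0\,,\qquad\int U\,(\s-\nu)\le\k\,.
\end{equation}
A very low level can be traded for a small cost.

\begin{lemma}\label{lemma: spread}
If $\nu\le\l$ spreads to level $\e$ at cost $\k$, and $s\in(0,1)$, then $\nu$ spreads to level $\e^s$ at cost $s\,\k$.
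\end{lemma}

\begin{proof}
Let $\s$ be as in \eqref{spread}, and write $z=(1-s)x+sy$. Let $\Sigma$ be the set of measures $\zeta\le\e^s\l$ that are the law of $z$ under some coupling of $\nu$ and $\s$. It is convex and weakly compact. Set
\[
D=(1-s)W_0(x)+s\,W_0(y)-W_0(z)\ge0\,.
\]
Given a convex Lipschitz function $\phi$, let $\g_n$ be the coupling of $\nu$ and $\s$ that Lemma \ref{lemma: transport} associates with $\phi+nW_0$. Comparing $\g_n$ with Strassen's coupling and using Jensen's inequality, we get
\[
\int(\phi+nW_0)(z)\,\dd\g_n\ge\int(\phi+nW_0)\,\nu\,.
\]
By the equality in \eqref{spread}, this reads
\[
\int\phi(z)\,\dd\g_n\ge\int\phi\,\nu+n\int D\,\dd\g_n\,.
\]
In particular $\int D\,\dd\g_n\to0$. Now apply Lemma \ref{lemma: transport}(iii) with $q_0=q_1=e^{-W_0}$ and $h=\e^se^{-U}$. It shows that the image of $e^{-D}\g_n$ is at most $\e^s\l$. Thus any weak limit point $\zeta$ of the laws of $z$ lies in $\Sigma$, and $\int\phi\,\dd\zeta\ge\int\phi\,\nu$.

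By \eqref{minimax}, there is $\zeta\in\Sigma$ with $\nu\prec\zeta$. By convexity, $\int\Phi\,(\zeta-\nu)\le s\int\Phi\,(\s-\nu)$ for $\Phi=W_0$ and for $\Phi=U$. Since also $\int W_0\,(\zeta-\nu)\ge0$, the measure $\zeta$ has all the required properties.
\end{proof}

We now construct the measures \eqref{form}. Property (iv) below says that their midpoints cover $\nu$, and (i) says that their two ends rarely fall together in a prescribed set $N$.

\begin{lemma}\label{lemma: coupling}
Let $M,\Lambda\ge1$, let $N\subset K$ be a Borel set, and suppose that $\nu\le\l$ spreads to level $1/(2\Lambda)$ at cost $\k$. For all large integers $j$ there are convex Lipschitz functions $W_j,\psi_j$ on $\R^d$ and Borel sets $\Omega_j\subset K$ with the following properties. Set
\[
\pi_j=e^{W_j(z)-(U+\psi_j)(x)-(U+\psi_j)(y)}\,\dd x\,\dd y\,,
\]
let $\ell_j$ be the density of $z$ under $\pi_j$, and let $\phi_j=\log^+(\l/(8\ell_j))$ on $\inte K$. Then, as $j\to\infty$:
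\begin{enumerate}
\item[(i)] the marginals of $\pi_j$ are at most $\l$, and $\pi_j(N\times N)\le\l(N)/M$;
\item[(ii)] $|K\setminus\Omega_j|\to0$, and $\psi_j/j\to W_0/2$ locally uniformly in $\inte K$;
\item[(iii)] $\int(U(x)+U(y)-2U(z))\,\dd\pi_j\le2\Lambda\k+o(1)$;
\item[(iv)] $\int_{\Omega_j}\phi_j\,(\l/8+\Lambda\nu)\le\Lambda\k+4M^2\l(N)+o(1)$;
\item[(v)] if $W_0=0$, then for every density $\nu'\le\nu\,1_{\Omega_j}$ there is $\s'\le M^2\Lambda^{-1}\ell_j\,1_{\Omega_j}$ with $\nu'\prec\s'$ and $\int W_j\,(\s'-\nu')=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof only, $C$ may depend on all the data, including $d$, but not on $j$. With $\s$ as in \eqref{spread}, set
\[
w=1+(M-1)1_N\,,\qquad\mu=w\,\l\,,\qquad c=\mu+\Lambda(\nu-\s)\ge\frac\l2+\Lambda\nu\,.
\]
Let $L=j^2$ and $\chi(t)=\sqrt{1+t^2}$. Among pairs $(W,\psi)$ of convex $L$-Lipschitz functions on $\R^d$ we minimize
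\[
J=\iint e^{W(z)-\psi(x)-\psi(y)}\,\dd\mu\,\dd\mu+2\int\psi\,\mu-\int W\,c+\frac1{\sqrt j}\int\chi(W-jW_0)\,\l\,.
\]

\medskip

\noindent{\it Step one: existence and bounds.} By convexity of $W_0$ and by \eqref{spread}, $J(jW_0,jW_0/2)\le C$. For an arbitrary pair, put $u=2\psi-W$ and $b(x)=e^{-2}\mu(\{y:|y-x|<1/L\})$. We restrict the double integral to $|x-y|<1/L$, and use $\int W(\mu-c)\ge0$ and $e^{-t}+t\ge|t|$. The first three terms of $J$ then add up to at least
\[
\int(b\,e^{-u}+u)\,\mu\ge\int\big(|u-\log b|+\log b\big)\,\mu\,.
\]
Covering $K$ by $CL^d$ cubes of diameter less than $1/L$ gives $\int\mu/b\le CL^d$. Thus $\int|\log b|\,\mu\le C\log j$ by Jensen's inequality. It follows that every pair with $J\le C$ satisfies
\begin{equation}\label{apriori}
\int|2\psi-W|\,\l+\frac1{\sqrt j}\int|W-jW_0|\,\l\le C\log j\,.
\end{equation}
Hence a minimizer $(W,\psi)$ exists, by the Arzel\`a-Ascoli theorem. We set
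\[
W_j=W+2W_0\,,\qquad\psi_j=\psi\,,\qquad\Omega_j=\Omega=\{x\in K:|\nabla W(x)|<L\}\,.
\]
By \eqref{apriori}, $W/j\to W_0$ and $\psi/j\to W_0/2$ in $L^1_{\rm loc}(\inte K)$. By convexity the convergence is locally uniform, and $|\nabla W|=O(j)$ on each compact subset of $\inte K$. As $L=j^2$, this proves (ii).

\medskip

\noindent{\it Step two: variations of $\psi$.} The function
\[
\hat\psi(x)=\log\int e^{W((x+y)/2)-\psi(y)}\,\dd\mu(y)
\]
is $L$-Lipschitz, and it is convex by H\"older's inequality. Moving $\psi$ towards $\hat\psi$ gives $\int(\hat\psi-\psi)(1-e^{\hat\psi-\psi})\,\mu\ge0$. The integrand is negative wherever $\hat\psi\ne\psi$, so $\hat\psi=\psi$ on $K$. In other words, both marginals of
\[
P=e^{W(z)-\psi(x)-\psi(y)}\,\dd\mu(x)\,\dd\mu(y)
\]
equal $\mu$. Moreover
\begin{equation}\label{P and pi}
w(x)\,w(y)\,\pi_j=e^{-D}P\,,\qquad D=W_0(x)+W_0(y)-2W_0(z)\in[0,C]\,.
\end{equation}
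The first marginal of $w(y)\,\pi_j$ is therefore at most $\l$, and (i) follows.

\medskip

\noindent{\it Step three: variations of $W$.} Let $\zeta$ be the density of $z$ under $P$. The first variation of $J$ with respect to $W$ is $\zeta-\tilde c$, where, for large $j$,
\[
\tilde c=c-j^{-1/2}\,\chi'(W-jW_0)\,\l\ge\frac\l4+\Lambda\nu\,.
\]
We claim that
\begin{equation}\label{order}
\tilde c\,1_\Omega\prec\zeta\,1_\Omega\,,\qquad\int_\Omega W\,(\zeta-\tilde c)=0\,.
\end{equation}
For a compact set $\Theta\subset\R^d$, let $W_\Theta$ be the supremum of the affine minorants of $W$ with gradient in $\Theta$, or $-\infty$ if there are none. At a point where $W$ is differentiable, $W_\Theta=W$ if and only if $\nabla W\in\Theta$.

Take $\Theta=\{|\theta|\le L'\}$ with $L'<L$. Let $\phi$ be convex and Lipschitz, and let $r\in\R$ be such that $\phi+rW\ge0$ on $K$. For small $t>0$ the function $\max\{W,(1+tr)W_\Theta+t\phi\}$ is convex and $L$-Lipschitz. Its difference quotients at $t=0$ are bounded on $K$, and converge a.e. to $(\phi+rW)1_{\{|\nabla W|\le L'\}}$. Letting $L'\to L$ we find
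\begin{equation}\label{variation}
\int_\Omega(\phi+rW)\,(\zeta-\tilde c)\ge0\,.
\end{equation}
Now take $\Theta=\{|\theta|=L\}$. The variation $\max\{W-t,W_\Theta\}$ has derivative $-1_\Omega$ a.e. on $K$, so $\int_\Omega(\zeta-\tilde c)\le0$. We may thus subtract any positive constant from $\phi$ in \eqref{variation}, which removes the sign condition. This proves \eqref{order}.

By monotone approximation, the order relation in \eqref{order} can be tested on every convex function on $\inte K$. If $\Phi$ is $U$ or $W_0$, shifted by a constant so as to be non-negative on $K$, then
\begin{equation}\label{chain}
\int\Phi\,\mu\ge\int\Phi\,\zeta\ge\int_\Omega\Phi\,\zeta\ge\int_\Omega\Phi\,\tilde c=\int\Phi\,\mu-\Lambda\int\Phi\,(\s-\nu)+o(1)\,.
\end{equation}
The first inequality is convexity, and the last step uses (ii) and $|\tilde c-c|\le\l/\sqrt j$. Thus each gap in \eqref{chain} is at most $\Lambda\k+o(1)$ for $U$, and is $o(1)$ for $W_0$. Since $\pi_j\le P$, the first gap gives (iii), as well as $\int D\,\dd P=o(1)$. The third gap and \eqref{order} give
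\begin{equation}\label{gap}
\int_\Omega(U+W_j)\,(\zeta-\tilde c)\le\Lambda\k+o(1)\,.
\end{equation}

\medskip

\noindent{\it Step four: proof of (iv) and (v).} The function $\ell_je^{-W_j}=e^{-U-\psi}\diamond e^{-U-\psi}$ is log-concave. Therefore
\[
\phi_j+U+W_j=\max\big\{U+W_j\,,\,W_0-\log(8\,\ell_je^{-W_j})\big\}
\]
is convex on $\inte K$. By \eqref{order} and \eqref{gap},
\begin{equation}\label{test}
\int_\Omega\phi_j\,\Big(\frac\l4+\Lambda\nu\Big)\le\int_\Omega\phi_j\,\zeta+\Lambda\k+o(1)\,.
\end{equation}
Let $\zeta'$ be the density of $z$ under $e^{-D}P$. By \eqref{P and pi}, $0\le\zeta-\zeta'\le C\ell_j$, and $\int(\zeta-\zeta')\le\int D\,\dd P=o(1)$. Since $\phi_j^2\,\ell_j\le\l$, the Cauchy-Schwarz inequality gives $\int\phi_j(\zeta-\zeta')=o(1)$. It also shows that both sides of \eqref{test} are finite. Again by \eqref{P and pi},
\[
\ell_j\le\zeta'\le M^2\ell_j\,,\qquad\int(\zeta'-\ell_j)\le2\mu(N)=2M\l(N)\,.
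\]
Where $\phi_j>2\log M$ we have $\zeta'\le\l/8$. Where $0<\phi_j\le2\log M$ we have $\zeta'\le\l/8+(\zeta'-\ell_j)$. Hence
\[
\int_\Omega\phi_j\,\zeta'\le\frac18\int_\Omega\phi_j\,\l+4M^2\l(N)\,,
\]
and (iv) follows from \eqref{test}.

Finally let $W_0=0$, so that $W_j=W$ and $\zeta\le M^2\ell_j$. Take a Strassen kernel from $\tilde c\,1_\Omega$ to $\zeta\,1_\Omega$. By the equality in \eqref{order}, Jensen's inequality for $W$ is an equality at $\tilde c\,1_\Omega$-almost every starting point. As $\Lambda\nu'\le\tilde c\,1_\Omega$, the image $\s'$ of $\nu'$ under this kernel satisfies (v).
\end{proof}

\section{An estimate for the holes}
We now bound the holes of $G$ inside a convex body, provided that they do not accumulate outside any convex set. We fix the absolute constants
\[
M=10^6\,,\qquad\Lambda_2=10^4M^2\,,\qquad s_0=10^{-6}/\Lambda_2\,,
\]
then choose $\Lambda_1$ so that $(M^2/\Lambda_1)^{s_0}\le1/(2\Lambda_2)$, and set $R=2\Lambda_1$.

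\begin{theorem}\label{thm: holes}
Let $G$ be compact, let $K$ be a convex body, and set $H=K\setminus G$. If
\begin{equation}\label{deep}
R\,|H\setminus K'|\le|K\setminus K'|\qquad\mbox{for every closed convex set $K'$}\,,
\end{equation}
then $|H|\le10^5\,\dfc(G)$.
\end{theorem}

\begin{proof}
Set $\eta=|H|$ and $\de=10^{-5}\eta$, and suppose for a contradiction that $\dfc(G)<\de$. Applying Lemma \ref{lemma: cut} to a polytope in $\inte K$ that nearly fills $K$, we find compact sets $A,B$ with
\begin{equation}\label{AB}
\frac{A+B}2\subset G\cap\inte K\,,\qquad|A|=|B|\ge|G\cap K|-\de\,.
\end{equation}

\medskip

\noindent{\it Step one: the first coupling.} Let $\Sigma$ be the set of densities $\s\le1_K/R$ of mass $\eta$. It is not empty, by \eqref{deep}. For convex $\phi$, the bathtub principle, and \eqref{deep} applied to the sublevel sets of $\phi$, give
\[
\max_{\s\in\Sigma}\int\phi\,\s=\min_{t\in\R}\Big\{t\,\eta+\frac1R\int_K(\phi-t)_+\Big\}\ge\int_H\phi\,.
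\]
By \eqref{minimax}, $1_H$ spreads to level $1/(2\Lambda_1)$ at cost $0$, for the choice $W_0=0$ and $\l=1_{\inte K}$. We apply Lemma \ref{lemma: coupling} with $N=H$ and $\Lambda=\Lambda_1$, fix a large $j$, and drop it from the notation. We obtain
\[
\pi=e^{W(z)}\beta(x)\beta(y)\,\dd x\,\dd y\,,\qquad\beta=1_{\inte K}\,e^{-\psi}\,,
\]
with marginals at most $1$, and with $\pi(H\times H)\le\eta/M$. Its midpoint density $\ell$, the function $\phi=\log^+(1/(8\ell))$ and the set $\Omega$ satisfy
\begin{equation}\label{first}
|K\setminus\Omega|\le\frac\eta{20}\,,\qquad\int_\Omega\phi\,\Big(\frac18+\Lambda_11_H\Big)\le5M^2\eta\,.
\end{equation}
For the rest of the proof we set
\[
e^{-U}=\beta\diamond\beta\,,\qquad h=(1_G\,\beta)\diamond\beta\,,\qquad p=h\,e^U\,.
\]
Then $U$ is convex and finite exactly on $\inte K$, and $\ell=e^{W-U}$. The number $p(z)$ is the conditional probability under $\pi$ that $x\in G$ given $z$. By symmetry it is also the conditional probability that $y\in G$.

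Let $\g,\psi^0,\psi^1$ be given by Lemma \ref{lemma: transport} for $1_A$, $1_B$, $\psi$ and $s=1/2$, and let $\rho$ be the midpoint density of $\g$. We apply Lemma \ref{lemma: transfer} to the triple $(1_A,1_B,1_{G\cap K})$. By \eqref{AB} it gives
\begin{equation}\label{rho}
\rho\le1_{G\cap K}\,,\qquad\int(1_{G\cap K}-\rho)\le\de\,,\qquad\pi(x,y\in G,\ z\in H)\le2\de\,.
\end{equation}
In particular $\int_H\ell\le2\,\pi(x\in H)+2\de\le3\eta$. Given $z$, both ends lie in $H$ with probability at least $1-2p$, and both lie in $G$ with probability at least $2p-1$. Therefore
\begin{equation}\label{half}
\int(1-p)\,\ell\le\eta\,,\qquad\int(1-2p)_+\,\ell\le\frac\eta M\,,\qquad\int_H(2p-1)_+\,\ell\le2\de\,.
\end{equation}
Consider the set
\[
H_1=\Big\{z\in H\cap\Omega:\ \frac1{16}\le\ell(z)\le12\,,\ p(z)\le0.55\Big\}\,.
\]
By \eqref{first}, the conditions $z\in\Omega$ and $\ell\ge1/16$ remove at most $\eta/10$ from $H$. The condition $\ell\le12$ removes at most $\eta/4$. By \eqref{half}, the last condition then removes at most $320\,\de$. Hence $|H_1|\ge\eta/2$.

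\medskip

\noindent{\it Step two: the second coupling.} We now use the setting of Section 3 with $W_0=W$ and the function $U$ just defined, so that $\l=\ell$. Let $\nu=1_{H_1}/16\le\ell$. Property (v) of the first coupling gives $\s$ with
\[
\nu\prec\s\,,\qquad\s\le\frac{M^2}{\Lambda_1}\,\ell\,1_\Omega\,,\qquad\int W(\s-\nu)=0\,.
\]
Since $-\log\ell\le\log8+\phi$ and $\phi\,\ell\le\phi/8$, we deduce from \eqref{first} that
\[
\int U\,(\s-\nu)=\int(\nu-\s)\log\ell\le\frac\eta{16}\,\log96+\frac{5M^4}{\Lambda_1}\,\eta\le\eta\,.
\]
By Lemma \ref{lemma: spread} and the choice of $\Lambda_1$, the density $\nu$ spreads to level $1/(2\Lambda_2)$ at cost $s_0\eta$.

We apply Lemma \ref{lemma: coupling} again, with $\Lambda=\Lambda_2$ and $N=\{p<0.9\}$. Note that $\ell(N)\le10\,\eta$ by \eqref{half}. Let $W_j,\psi_j,\pi_j,\ell_j,\phi_j,\Omega_j$ be the resulting objects, and let $j$ be large. By (iv), $\int_{\Omega_j}\phi_j\,\nu\le\eta/200$. The mass of $\nu$ is at least $\eta/32$, so by (ii) we have $\nu(\{\phi_j\le\log2\})\ge\eta/64$. On this set $\ell_j\ge\ell/16\ge\nu/16$. Thus
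\[
\pi_j(z\in H_1)\ge\frac\eta{1024}\,.
\]
On the other hand, (i), (iii) and \eqref{half} give
\begin{gather*}
\pi_j(N\times N)\le\frac{10\,\eta}M\,,\qquad\pi_j\big(\min\{p(x),p(y)\}<0.45\big)\le\frac{20\,\eta}M\,,\\
\pi_j\big(U(x)+U(y)-2U(z)>0.1\big)\le20\,\Lambda_2s_0\,\eta+o(1)\,.
\end{gather*}
So on a set of $\pi_j$-measure at least $\eta/2000$ we have
\[
p(x)p(y)-p(z)^2\,e^{U(x)+U(y)-2U(z)}\ge0.9\cdot0.45-(0.55)^2\,e^{0.1}\ge0.07\,.
\]
Recalling that $h=p\,e^{-U}$, and writing $k_j=e^{W_j(z)-\psi_j(x)-\psi_j(y)}$, we conclude that
\begin{equation}\label{violation}
\iint\Big(h(x)h(y)-h(z)^2\Big)_+\,k_j\,\dd x\,\dd y\ge3\cdot10^{-5}\,\eta=3\de\,.
\end{equation}

\medskip

\noindent{\it Step three: the contradiction.} We show that the integral in \eqref{violation} is at most $2\de+o(1)$. By \eqref{AB} and Lemma \ref{lemma: transport}(i), the triple $(1_Ae^{-\psi^0},1_Be^{-\psi^1},1_G\beta)$ is admissible. Hence so is $(f,g,h)$, where
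\[
f=(1_Ae^{-\psi^0})\diamond\beta\,,\qquad g=(1_Be^{-\psi^1})\diamond\beta\,.
\]
For $(a,b,c)\in A\times B\times K$ put $x=(a+c)/2$, $y=(b+c)/2$ and $z=(x+y)/2$. Consider the measure
\[
\Pi=e^{W(z)-\psi((a+b)/2)}\,\beta(c)\,\dd\g(a,b)\,\dd c\,.
\]
Let $\g_0$ be the law of $(x,y)$ under $\Pi$, and let $\xi_0,\xi_1$ be its marginals. The law of $((a+b)/2,c)$ is $\pi$ multiplied by $\rho$ in the first variable. So by \eqref{rho} the total mass $m$ of $\Pi$ satisfies
\begin{equation}\label{mass}
m\ge\pi(G\times K)-\de=\int e^Wh-\de\,.
\end{equation}
The function $f$ is the density of $x$ under $e^{-\psi^0(a)}\beta(c)\,\dd\g\,\dd c$, and $\Pi$ has a bounded density with respect to this measure. Relative entropy does not increase under a map, by Jensen's inequality. Hence
\[
\int\xi_0\log\frac{\xi_0}f\le\int\Big(W(z)-\psi\Big(\frac{a+b}2\Big)+\psi^0(a)\Big)\,\dd\Pi\,.
\]
The same holds for $\xi_1$, $g$ and $\psi^1(b)$. Averaging, and using the equality in Lemma \ref{lemma: transport}(i), we get
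\begin{equation}\label{entropy}
\frac12\int\xi_0\log\frac{\xi_0}f+\frac12\int\xi_1\log\frac{\xi_1}g\le\int W(z)\,\dd\g_0\,.
\end{equation}

Let $\g_j$ be the coupling of $\xi_0$ and $\xi_1$ that Lemma \ref{lemma: transport} associates with $\psi_j$, so that $\int\psi_j(z)\,\dd\g_j\ge\int\psi_j(z)\,\dd\g_0$. Under any coupling of $\xi_0$ and $\xi_1$, the midpoint lies in $\frac14(A+B)+\frac12K$, which is a compact subset of $\inte K$. There $\psi_j/j\to W/2$ uniformly, and so
\[
\int W(z)\,\dd\g_j\ge\int W(z)\,\dd\g_0-o(1)\,.
\]
Let $\rho_j\le h$ be the density that Lemma \ref{lemma: transfer} associates with $(f,g,h)$ and $\g_j$. From $e^t\ge1+t$, \eqref{entropy} and \eqref{mass} we obtain
\begin{align*}
\int e^W\rho_j&=\int\exp\Big(W(z)+\frac12\log\frac f{\xi_0}(x)+\frac12\log\frac g{\xi_1}(y)\Big)\,\dd\g_j\\
&\ge m-o(1)\ge\int e^Wh-\de-o(1)\,.
\end{align*}
Finally we apply \eqref{transfer} with $k=k_j$. Since $p\le1$ and the marginals of $\pi_j$ are at most $e^{W-U}$, the integral in \eqref{violation} is at most
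\[
2\int(h-\rho_j)(x)\,e^{U(x)}\,p(y)\,\dd\pi_j\le2\int(h-\rho_j)\,e^W\le2\de+o(1)\,.
\]
This contradicts \eqref{violation} for large $j$.
\end{proof}

\section{Improvement in the Brunn-Minkowski and Pr\'ekopa-Leindler inequalities}
It remains to control the part of $G$ outside the approximating convex set. The next lemma adds to a polytope a layer that $G$ almost fills.

\begin{lemma}\label{lemma: growth}
Let $G$ be compact, and let $K$ be a convex polytope such that $\eta=|G\setminus K|$ satisfies $0<\eta\le4|K|$. For every $s\in(0,1/20]$ there is a convex polytope $K'\supset K$ with
\[
|K'\setminus K|\le(1+6s)\,s\,\eta\,,\qquad|G\setminus K'|\le\frac\eta{1+s}+2\,\dfc(G)+2\,|K\setminus G|\,.
\]
\end{lemma}

\begin{proof}
Write $K=\bigcap_i\{l_i\le0\}$, with one affine function $l_i$ for each facet. Assume $K\subset\B$, and let $\mu=1_{G\setminus K}+\e\,1_{\B\setminus K}$ with $\e>0$ small. Let $m$ be the mass of $\mu$. For $b=(b_i)$ put $V_i=e^{-b_i}l_i$ and $V=\max_iV_i$, and consider
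\[
\Psi(b)=s\int\log V\,\dd\mu+\int_K\log^+\frac1{|V|}\,.
\]
Let $\overline b$ and $\underline b$ be the largest and the smallest of the $b_i$. Each half-space $\{l_i>0\}$ has positive $\mu$-measure. So for some $c,C>0$ independent of $b$,
\[
\Psi(b)\ge c\,(\overline b-\underline b)-s\,m\,\overline b+|K|\max\{\overline b,0\}-C\,.
\]
As $0<s\,m<|K|$, the function $\Psi$ attains its minimum. Its partial derivatives vanish there. With $Q_i=\{V=V_i\}$, this means that
\begin{equation}\label{balance}
|Q_i\cap\{-1<V<0\}|=s\,\mu(Q_i)\,,\qquad\forall i\,.
\end{equation}
We take $K'=\{V\le1\}$. By \eqref{balance}, $|\{V\le-1\}|=|K|-s\,m$. Then \eqref{BM} gives $|K'|\,(|K|-s\,m)\le|K|^2$, which implies the first estimate when $\e$ is small.

For the second, take any pair $A,B$ as in the definition of $\dfc(G)$, and let $A_i,B_i,\de_i$ be given by Lemma \ref{lemma: cut}. Fix $i$, and set $T(r)=|G\cap Q_i\cap\{V\ge r\}|$. We apply Lemma \ref{lemma: cut} twice more, to $A_i,B_i,G\cap Q_i$ and the half-spaces $\{V_i\ge\pm1\}$. This gives $A^\pm\subset A_i$ and $B^\pm\subset B_i$ with
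\[
|A^\pm|=|B^\pm|\ge T(\pm1)-\de_i\,,\qquad\frac{A^\pm+B^\pm}2\subset\{V_i\ge\pm1\}\,.
\]
If these four sets are non-empty, the minima of $V_i$ on them have a non-negative sum. Thus one of $\frac12(A^++B^-)$ and $\frac12(A^-+B^+)$ lies in $G\cap Q_i\cap\{V\ge0\}$. By \eqref{BM}, in all cases,
\begin{equation}\label{tails}
(T(1)-\de_i)_+\,(T(-1)-\de_i)_+\le T(0)^2\,.
\end{equation}
Put $e_i=\de_i+|Q_i\cap K\setminus G|$. By \eqref{balance}, $T(-1)-\de_i\ge(1+s)T(0)-e_i$. We claim that
\[
T(1)\le\frac{T(0)}{1+s}+2e_i\,.
\]
If $e_i\ge s\,T(0)/2$ this follows from $T(1)\le T(0)$. Otherwise \eqref{tails} gives
\[
T(1)-\de_i\le\frac{T(0)^2}{(1+s)T(0)-e_i}\le\frac{T(0)}{1+s}+e_i\,.
\]
We conclude by summing over $i$ and taking the infimum over $A,B$.
\end{proof}

\begin{theorem}\label{thm: defect}
There is an absolute constant $C$ such that, for every compact set $G\subset\R^d$, some compact convex set $K$ satisfies $|G\Delta K|\le C\,\dfc(G)$.
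\end{theorem}

\begin{proof}
We may assume that $|G|>0$. Set
\[
\E(G)=\min\Big\{|G\setminus K|+R\,|K\setminus G|:\mbox{$K$ compact and convex}\Big\}\,.
\]
The minimum is attained by some $K\subset{\rm co}(G)$, by Blaschke's selection theorem.

\medskip

\noindent{\it Step one}: We show that, for an absolute constant $C_0$,
\begin{equation}\label{bootstrap}
\E(G)\le\frac34\,|G|\qquad\Longrightarrow\qquad\E(G)\le C_0\,\dfc(G)\,.
\end{equation}
Let $K$ be a minimizer and $\eta=|G\setminus K|$. Then $|K|\ge|G|/4$ and $\eta\le3|K|$. Comparing $K$ with $K\cap K'$ gives \eqref{deep}. So $|K\setminus G|\le10^5\,\dfc(G)$ by Theorem \ref{thm: holes}.

Suppose $\eta>0$. Replacing a convex set $K$ by $K'\supset K$ changes the functional by $R\,|K'\setminus K|-(R+1)\,|G\cap K'\setminus K|$. We apply Lemma \ref{lemma: growth}, with $s=1/(20R)$, to polytopes converging to $K$. In the limit, minimality gives
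\begin{align*}
0&\le R\,(1+6s)\,s\,\eta-(R+1)\Big(\frac{s\,\eta}{1+s}-2\,\dfc(G)-2\,|K\setminus G|\Big)\\
&\le-\frac{s\,\eta}2+2(R+1)\Big(\dfc(G)+|K\setminus G|\Big)\,.
\end{align*}
This bounds $\eta$ by an absolute multiple of $\dfc(G)$, and proves \eqref{bootstrap}.

\medskip

\noindent{\it Step two}: We remove the hypothesis in \eqref{bootstrap}. Since $\E(G)\le|G|$, we may assume that $\dfc(G)<|G|/(4C_0)$. Start from a closed box $Q_0\supset G$. Given $Q_n$, cut it into two closed boxes that carry equal parts of $G$, using the coordinate directions in cyclic order. Choose $Q_{n+1}$ among the two by a fair coin. Set $G_n=G\cap Q_n$, so that $|G_n|=2^{-n}|G|$.

By \eqref{superadd}, $\dfc(G_n)/|G_n|$ is a non-negative supermartingale. By the maximal inequality, with probability at least $1/2$,
\begin{equation}\label{branch}
C_0\,\dfc(G_n)\le\frac{|G_n|}2\,,\qquad\forall n\ge0\,.
\end{equation}
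Each cut halves the expected length of one side, so ${\rm diam}\,Q_n\to0$ in probability. For $r>0$, the expectation of $|Q_n\setminus G|/|G_n|$ on the event $\{{\rm diam}\,Q_n<r\}$ is at most $|\{0<{\rm dist}(\cdot,G)<r\}|/|G|$. This tends to $0$ with $r$, because $G$ is compact. Hence $|Q_n\setminus G|/|G_n|\to0$ in probability.

There are therefore a realization satisfying \eqref{branch} and an index $n$ with $\E(G_n)\le R\,|Q_n\setminus G|\le|G_n|/2$. Whenever $k\ge1$ and $\E(G_k)\le|G_k|/2$, using a minimizer for $G_k$ as a competitor gives $\E(G_{k-1})\le\frac34|G_{k-1}|$. Then $\E(G_{k-1})\le|G_{k-1}|/2$ by \eqref{bootstrap} and \eqref{branch}. By downward induction $\E(G)\le|G|/2$, and \eqref{bootstrap} applies to $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: BM}]
We prove the statement for the measure $e^{\omega\cdot x}\Leb$, with $C$ independent of $\omega$. We may assume that $\de$ is smaller than an absolute constant, since otherwise $K_E$ and $K_F$ can be points. Choose compact sets $A\subset E$ and $B\subset F$ with $|A|=|B|=1-\de$, and let $G=\frac12(A+B)$. Then $|G|-|A|\le2\de$, and $|\frac12(E+F)\setminus G|\le2\de$ by \eqref{BM}.

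By Theorem \ref{thm: defect} and approximation, there is a convex polytope $K$ with $|G\Delta K|\le C\de$. By Lemma \ref{lemma: cut}, there are compact sets $A'\subset A$ and $B'\subset B$ with
\[
|A'|=|B'|\ge1-C\de\,,\qquad\frac{{\rm co}(A')+{\rm co}(B')}2\subset K\,.
\]
By \eqref{BM}, $|{\rm co}(A')|\,|{\rm co}(B')|\le|K|^2\le1+C\de$. So each of the two hulls has measure at most $1+C\de$. We intersect the larger one with a half-space to make the measures equal, and call the resulting sets $K_E$ and $K_F$. They differ from $E$ and $F$ by at most $C\de$. Their average is a subset of $K$ of measure at least $1-C\de$, and \eqref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Here $\omega=0$. By Remark \ref{rem: sharp}(iii), $\Gamma(d)$ is bounded below by a positive absolute constant. As $\a(E;F)\le1$, we may thus assume that $\de$ is small. By \eqref{main}, the sets $K_E$ and $K_F$, rescaled to unit volume, satisfy \eqref{hyp} with $C\de$ in place of $\de$. Then \eqref{convex case} and \eqref{main} give $\a(E;F)\le C\de+C\sqrt{\Gamma(d)\,\de}$, which suffices.
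\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: PL}]
Give $\R^d\times\R$ the measure with Lebesgue density $e^t$ at $(x,t)$. The sets
\[
E=\{(x,t):e^t<f(x)\}\,,\qquad F=\{(x,t):e^t<g(x)\}
\]
have measure $1$. Their average lies in $S=\{(x,t):e^t<h(x)\}$, which has measure at most $1+\de$. The proof of Theorem \ref{thm: BM} gives convex sets $K_E$, $K_F$ and $\frac12(K_E+K_F)$ that differ from $E$, $F$ and $S$ by at most $C\de$. Define
\[
f_0(x)=\int_\R1_{K_E}(x,t)\,e^t\,\dd{\mathcal L}^1(t)\,,
\]
and define $g_0$ and $h_0$ in the same way from the other two convex sets. These functions are log-concave and form an admissible triple, by the Pr\'ekopa-Leindler inequality on $\R$. The same formula applied to $E$, $F$ and $S$ returns $f$, $g$ and $h$. Hence each of the three $L^1$ distances is at most $C\de$.
\end{proof}

\end{document}
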